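\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\oh}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\q}{\mathfrak q}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Solidity of Weakly Semiprojective $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every separable, weakly semiprojective, $\Z$-stable
$C^*$-algebra is nuclear, with no assumption of exactness or simplicity.
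This comes from a solidity property of all weakly semiprojective algebras.
It follows that a separable, simple, $\Z$-stable algebra in the UCT class is
weakly semiprojective precisely when it is a Kirchberg algebra whose
$K$-groups are direct sums of cyclic groups.
\end{abstract}

\maketitle

\section*{Introduction}

Semiprojectivity entered the theory of $C^*$-algebras through shape theory, in
the work of Effros and Kaminker \cite{EK} and of Blackadar \cite{Bl85}.
Loring's \emph{weak semiprojectivity} \cite{Lo} is the part of it that concerns
stability. It says that approximate solutions of the defining relations of an
algebra, in any $C^*$-algebra, are close to exact solutions. Algebras that are
semiprojective in Blackadar's sense are weakly semiprojective.

The simple examples beyond matrix algebras have all been found among the
Kirchberg algebras, that is, the separable, nuclear, simple, purely infinite
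$C^*$-algebras. Blackadar began their systematic study in \cite{Bl04}.
Spielberg \cite{Sp} and Lin \cite{Lin} proved that a Kirchberg algebra
satisfying the universal coefficient theorem (UCT) is weakly semiprojective
exactly when its $K$-groups are direct sums of cyclic groups. Enders \cite{En}
proved that it is semiprojective exactly when they are finitely generated, and
gave a criterion in $KK$-theory that does not need the UCT. These theorems rest
on classification, so they all take nuclearity as a hypothesis. Stability alone
does not imply nuclearity, since the full group algebra $C^*(F_2)$ is
semiprojective. The standard obstruction for simple non-nuclear algebras comes
from approximation by matrices, as in the case of $C^*_r(F_n)$ (\cite{HL}), and
it says nothing about infinite algebras. Nor does $K$-theory help. For any
separable simple $B$, the algebra $B\otimes\oh_2$ is simple and purely
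infinite, satisfies the UCT, and has zero $K$-groups.

In this paper we show that nuclearity is a consequence of weak semiprojectivity
for algebras absorbing the Jiang--Su algebra $\Z$, and in particular for those
absorbing $\oh_\infty$ or $\oh_2$. More generally, we prove the following
(Theorem \ref{tensor}).

\smallskip
\emph{If $B$ is unital and $A\otimes B$ is weakly semiprojective, then $A$ is
nuclear or $B$ is residually finite-dimensional.}
\smallskip

\noindent
Thus the lists of Spielberg, Lin and Enders are complete among all separable,
simple, $\Z$-stable algebras in the UCT class (Corollary \ref{simple}). Behind
this is a property of arbitrary weakly semiprojective algebras, analogous to
Ozawa's solidity of free group factors \cite{Oz04}: a subalgebra with
expectation is nuclear unless its asymptotic relative commutant has a
finite-dimensional representation (Theorem \ref{solid}). We do not decide
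whether a simple weakly semiprojective algebra can fail to be nuclear. Our
results show that a unital one would have to be tensorially prime.

The difficulty is to produce useful approximate representations of an algebra
about which we know only that it is not nuclear. We start from unitaries in the
commutant of a representation that witness non-injectivity, and use them to run
a random walk indexed by a tree. This gives a commuting representation of a
lamplighter group $\Gamma$ over $F_2$. Because the walk is transient, the
representation of the algebra can be deformed in norm, inside the commutant of
$\Gamma$, until it is tensor independent of $\Gamma$. Lifting this homotopy, we
obtain a representation in which a certain operator has an isolated eigenvalue
of finite multiplicity. The relative commutant acts on the eigenspace.

Several of these steps have antecedents. That non-amenability yields a free
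group once Bernoulli randomness is added is the theme of \cite{GL}, and walks
indexed by trees are studied in \cite{BP}. The twisting of $\Gamma$ that drives
our deformation is in the spirit of Popa's malleability \cite{Po}. The estimate
of an essential norm is the method of Akemann and Ostrand \cite{AO}, as
developed by Ozawa \cite{Oz04,Oz06}. Homotopy lifting is due to Blackadar
\cite{Bl16} for semiprojective algebras, and its asymptotic forms to Carri\'on
and Schafhauser \cite{CS} and Shulman \cite{Sh}.

Section 1 contains the lifting argument. Section 2 constructs the deformation,
and makes no use of semiprojectivity. Section 3 combines the two.

We write $\otimes$ for the spatial tensor product, and $\K(H)\subseteq\B(H)$
for the compact and the bounded operators on $H$. Inner products are linear in
the first variable.

\section{Lifting Along Homotopies}

We use the form of Loring's definition established in \cite[Theorem 3.1]{EL}.

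\begin{definition}\label{wsp}
A separable $C^*$-algebra $A$ is \emph{weakly semiprojective} if the following
holds. Let $I$ be the closure of an increasing union of ideals $I_n$ in a
$C^*$-algebra $B$. Then every $*$-homomorphism $A\to B/I$ can be approximated
in norm, on any finite subset of $A$, by $*$-homomorphisms that lift to $B/I_n$
for some $n$.
\end{definition}

We will apply this with $B=\prod_kD_k$ and $I_n=\bigoplus_{k\le n}D_k$. It then
says that a $*$-homomorphism $A\to\prod_kD_k/\bigoplus_kD_k$ is approximated on
finite sets by sequences of $*$-homomorphisms $A\to D_k$.

The next lemma is a variant of the homotopy lifting theorems cited above. We
include the short proof.

\begin{lemma}\label{lift}
Let $A$ be weakly semiprojective, let $q:D\to N$ be a surjective
$*$-homomorphism, and let $(\alpha_t)_{0\le t\le1}$ be a point-norm continuous
path of $*$-homomorphisms $A\to N$. Suppose that $\alpha_1=q\circ\psi$ for a
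$*$-homomorphism $\psi:A\to D$. Then for every finite $S\subseteq A$ and
$\epsilon>0$ there is a $*$-homomorphism $\phi:A\to D$ with
$\|q\phi(a)-\alpha_0(a)\|<\epsilon$ for $a\in S$.
\end{lemma}

\begin{proof}
Passing to subalgebras, we may assume that $D$ is separable. Let $(e_n)$ be an
approximate unit of $I=\ker q$ that is quasicentral for $D$, and put
$D_\infty=\ell^\infty(D)/c_0(D)$. By quasicentrality there is a
$*$-homomorphism
\[
\Theta:C([0,1],D)\to D_\infty,\qquad\Theta(f\otimes d)=(f(e_n)d)_n .
\]
If $f(1)=0$ and $d\in I$, then $f(e_n)d\to0$. So $\Theta$ vanishes on
$C_0([0,1),I)$. This ideal is the kernel of the surjection
$h\mapsto(h(1),q\circ h)$ of $C([0,1],D)$ onto the mapping cylinder
\[
\{(d,k)\in D\oplus C([0,1],N): q(d)=k(1)\}.
\]
Hence $\Theta$ descends to the cylinder. Composing it with
$a\mapsto(\psi(a),(\alpha_t(a))_t)$, we get a $*$-homomorphism
$\Phi:A\to D_\infty$. Since $q(f(e_n)d)=f(0)q(d)$, the image of $\Phi(a)$ in
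$N_\infty$ is the constant sequence $\alpha_0(a)$. Weak semiprojectivity now
gives $*$-homomorphisms $\phi_n:A\to D$ with
$\limsup_n\|q\phi_n(a)-\alpha_0(a)\|<\epsilon$ for $a\in S$. Take
$\phi=\phi_n$ with $n$ large.
\end{proof}

Let $\Gamma$ be a countable group, with left and right regular representations
$\lambda$ and $\rho$, and let $H'$ be a separable Hilbert space. We write
$\rho(g)$ also for $\rho(g)\otimes1$ on $\ell^2(\Gamma)\otimes H'$. On this
space consider the $C^*$-algebra
\begin{equation}\label{E}
\E=C^*_\lambda(\Gamma)\otimes\K(H')+1\otimes\B(H').
\end{equation}

\begin{proposition}\label{approx}
Let $A$ be weakly semiprojective. Let $(\alpha_t)_{0\le t\le1}$ be a point-norm
continuous path of representations of $A$ on $\ell^2(\Gamma)\otimes H'$
commuting with $\rho(\Gamma)$, such that $\alpha_1(A)\subseteq1\otimes\B(H')$.
Then for every finite $S\subseteq A$, every vector $\zeta$ and every
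$\epsilon>0$, there is a $*$-homomorphism $\phi:A\to\E$ with
\[
\|\phi(a)\zeta-\alpha_0(a)\zeta\|<\epsilon\quad\text{for }a\in S.
\]
\end{proposition}

\begin{proof}
Let $N=\rho(\Gamma)'$, which equals $\E''$. Let $D$ be the $C^*$-algebra of
bounded sequences in $\E$ that converge $*$-strongly, and let $q:D\to N$ send a
sequence to its limit. The $*$-strong topology is metrizable on bounded sets,
so $q$ is onto by Kaplansky's density theorem. Constant sequences give a lift
of $\alpha_1$. By Lemma \ref{lift} there is a $*$-homomorphism $A\to D$ whose
composition with $q$ is as close as we wish to $\alpha_0$ on $S$. A
sufficiently late coordinate of it is the required $\phi$.
\end{proof}

\section{Deforming a Representation}

\begin{definition}
For a family $y=(y_i)$ of $m$ unitaries on a Hilbert space $H_0$, put
\[
r(y)=\Big\|\frac1m\sum_iy_i\otimes\overline{y_i}\Big\|,
\]
the norm being taken on $H_0\otimes\overline{H_0}$.
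\end{definition}

This is a spatial tensor norm. So it does not increase when a unital
$*$-homomorphism, linear or conjugate linear, is applied to the $y_i$.

Throughout this section $A$ is a separable $C^*$-algebra, $\alpha$ is a
representation of $A$ on a separable Hilbert space $H_0$, and
$y=(y_i)_{i\in\mathbb Z_m}$ is a family of unitaries in $\alpha(A)'$ with
\[
r:=r(y)<1/6 .
\]

Let $F$ be the free group on $s_1,s_2$. Its Cayley tree has edge set
$E=F\times\{1,2\}$, the edge $(w,j)$ being directed from $w$ to $ws_j$, and $F$
acts on it by left translation. Let $[w]\subseteq E$ be the set of edges on the
geodesic from $1$ to $w$, and let $|w|$ be their number. Put
\[
\Omega=\mathbb Z_m^E,\qquad\Omega'=\{0,1\}^E,\qquad X=\Omega\times\Omega',
\]
with the uniform product measures and the shift actions
$(v\omega)(e)=\omega(v^{-1}e)$. Let $L$ be the group of characters of the
compact group $\Omega$. From now on
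\[
\Gamma=L\rtimes F\cong(\mathbb Z_m\times\mathbb Z_m)\wr F .
\]

Let $x=(\omega,\omega')\in X$. Suppose that the geodesic from $1$ to $w$
traverses the edges $e_1,\dots,e_l$ in that order, and let $\epsilon_k=\pm1$
according as $e_k$ is traversed forwards or backwards. Define
\[
Y(w,x)=y_{\omega(e_1)}^{\epsilon_1}\cdots y_{\omega(e_l)}^{\epsilon_l},
\qquad n(w,x)=\sum_{k=1}^l\epsilon_k\,\omega'(e_k).
\]
Then $|n(w,x)|\le|w|$. Since backtracking cancels, we have
\begin{equation}\label{cocycle}
\begin{aligned}
Y(vw,x)&=Y(v,x)\,Y(w,v^{-1}x),\\
n(vw,x)&=n(v,x)+n(w,v^{-1}x).
\end{aligned}
\end{equation}
Hence for each real $t$ there is a unitary representation $\sigma_t$ of
$\Gamma$ on $H=L^2(X,H_0)$, given for $\chi\in L$ and $w\in F$ by
\begin{align*}
(\sigma_t(\chi)\zeta)(x)&=\chi(\omega)\zeta(x),\\
(\sigma_t(w)\zeta)(x)&=e^{i\pi t\,n(w,x)}\,Y(w,x)\,\zeta(w^{-1}x).
\end{align*}
We let $\alpha(A)$ act on $H$ pointwise. It commutes with every
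$\sigma_t(\Gamma)$. We regard $H_0$ as the subspace of constant functions.

\begin{lemma}\label{coarse}
There are a separable Hilbert space $H'$ and a unitary
$U:H\to\ell^2(\Gamma)\otimes H'$ such that $U\sigma_1(g)U^*=\rho(g)$ for
$g\in\Gamma$, and $U\alpha(A)U^*\subseteq1\otimes\B(H')$.
\end{lemma}

\begin{proof}
For a finite set $R\subseteq E$ let
$\varepsilon_R(\omega')=(-1)^{\sum_{e\in R}\omega'(e)}$. These functions form
an orthonormal basis of $L^2(\Omega')$. So $H$ is the orthogonal sum of the
subspaces $H_R=\varepsilon_R\,L^2(\Omega,H_0)$. Since
$(-1)^{n(w,x)}=\varepsilon_{[w]}(\omega')$, we have
\[
\sigma_1(w)H_R=H_{w\cdot R},\qquad\text{where }w\cdot R=wR\,\triangle\,[w].
\]
This action of $F$ on the finite subsets of $E$ is free. Indeed, if
$w\cdot R=R$, then $[w^k]=R\,\triangle\,w^kR$ for all $k$. So the lengths
$|w^k|$ are bounded, and $w=1$.

Choose a set $\mathcal R$ of orbit representatives, and let
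$H'=\bigoplus_{R\in\mathcal R}\varepsilon_RH_0$. The subspaces
$\sigma_1(\chi)H'$, $\chi\in L$, are orthogonal and span
$\bigoplus_{R\in\mathcal R}H_R$. Every element of $\Gamma$ is uniquely of the
form $w\chi$, so $H=\bigoplus_{g\in\Gamma}\sigma_1(g)H'$. Moreover $H'$ reduces
$\alpha(A)$. The unitary defined by
$U\sigma_1(g)\zeta=\delta_{g^{-1}}\otimes\zeta$, for $\zeta\in H'$, has the
stated properties.
\end{proof}

The next lemma transfers the variation in $t$ from the group to the algebra.
The point is that the resulting variation of the algebra is continuous in norm.

\begin{lemma}\label{flow}
There is a one-parameter unitary group $(W_t)$ on $H$ such that
\begin{enumerate}
\item[(i)] $W_t\sigma_0(g)W_t^*=\sigma_t(g)$ for all $g\in\Gamma$;
\item[(ii)] $t\mapsto W_t^*\alpha(a)W_t$ is norm continuous for all $a\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose unitaries $u_1,u_2,\dots$ with dense span in $\alpha(A)+\mathbb C1$, and
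an injective positive trace class operator $K_0$ on $H_0$. The map
\[
\Lambda(T)=\sum_{k\ge1}2^{-k-1}(u_kTu_k^*+u_k^*Tu_k)
\]
is positive and preserves the trace. So $K=\sum_{l\ge0}2^{-l}\Lambda^l(K_0)$ is
positive, injective and of trace class, and $\Lambda(K)\le2K$. In particular
\begin{equation}\label{quasi}
u_k^*Ku_k\le2^{k+2}K,\qquad u_kKu_k^*\le2^{k+2}K .
\end{equation}
For $\zeta\in H$ put
\[
\q(\zeta)=\sum_{w\in F}\int_X2^{n(w,x)}\,
\big\|K^{1/2}Y(w,x)^*\zeta(x)\big\|^2\,dx\ \in[0,\infty].
\]
As a sum of bounded positive quadratic forms, $\q$ is a closed form. The term
with $w=1$ shows that $\q(\zeta)>0$ for $\zeta\ne0$.

We claim that $\q$ is densely defined. Let
$h=\frac1m\sum_iy_i\otimes\overline{y_i}$. The values of $\omega$ on the edges
of a geodesic are independent. So $\int Y(w,x)\otimes\overline{Y(w,x)}\,dx$ is
a product of $|w|$ factors, each equal to $h$ or $h^*$. For
$\eta,\eta'\in H_0$, evaluating this operator on the vectors
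$\eta'\otimes\overline{\eta'}$ and $\eta\otimes\overline\eta$ gives
\[
\int_X|\ip{Y(w,x)\eta'}{\eta}|^2\,dx\le r^{|w|}\,\|\eta'\|^2\|\eta\|^2 .
\]
Letting $\eta'$ run over an eigenbasis of $K$, we obtain
\[
\int_X\|K^{1/2}Y(w,x)^*\eta\|^2\,dx\le r^{|w|}\,\Tr(K)\,\|\eta\|^2 .
\]
Therefore, for $f\in L^\infty(X)$,
\[
\q(f\eta)\le\|f\|_\infty^2\,\Tr(K)\,\|\eta\|^2\sum_{w\in F}(2r)^{|w|}.
\]
There are $4\cdot3^{l-1}$ words of length $l\ge1$, and $6r<1$. So the sum is
finite, and the claim follows.

Hence there is an injective positive self-adjoint operator $Z$ on $H$ such that
$Z^{1/2}$ has domain $\{\q<\infty\}$ and $\q(\zeta)=\|Z^{1/2}\zeta\|^2$ there.
We put
\[
W_t=Z^{i\pi t/\log2}.
\]

(i) The form $\q$ is invariant under multiplication by functions of modulus
one. So $Z$ commutes with $L^\infty(X)$, and in particular with $\sigma_0(L)$.
Let $v\in F$. We have $(\sigma_0(v)^*\zeta)(x)=Y(v,vx)^*\zeta(vx)$. Substituting
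$v^{-1}x$ for $x$ in the integrals and using \eqref{cocycle}, we get
\begin{align*}
\q(\sigma_0(v)^*\zeta)
&=\sum_w\int_X2^{n(vw,x)-n(v,x)}\,\|K^{1/2}Y(vw,x)^*\zeta(x)\|^2\,dx\\
&=\q\big(2^{-n(v,\cdot)/2}\zeta\big).
\end{align*}
The function $n(v,\cdot)$ is bounded, and so
$\sigma_0(v)Z\sigma_0(v)^*=2^{-n(v,\cdot)}Z$. Taking imaginary powers and
rearranging gives
\[
Z^{is}\sigma_0(v)Z^{-is}=2^{is\,n(v,\cdot)}\sigma_0(v).
\]
For $s=\pi t/\log2$ the right side is $\sigma_t(v)$.

(ii) It suffices to show that $s\mapsto Z^{is}uZ^{-is}$ is norm continuous for
$u=u_k$. Put $c=2^{k+2}$. Since $u$ commutes with each $Y(w,x)$, it follows from
\eqref{quasi} that
\[
\q(u\zeta)\le c\,\q(\zeta),\qquad\q(u^*\zeta)\le c\,\q(\zeta).
\]
Let $\eta,\eta'\in H$ be unit vectors in the spectral subspace of $Z$ for some
compact subset of $(0,\infty)$. The function
\[
f(z)=\ip{uZ^{-z}\eta}{Z^{\bar z}\eta'}
\]
is entire, and bounded on the strip $|\re z|\le\frac12$. On the edges of the
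strip we have
\begin{align*}
|f(z)|&\le\|Z^{1/2}uZ^{-z}\eta\|\le\sqrt c&&(\re z=\tfrac12),\\
|f(z)|&\le\|Z^{1/2}u^*Z^{\bar z}\eta'\|\le\sqrt c&&(\re z=-\tfrac12).
\end{align*}
By the three lines theorem $|f|\le\sqrt c$ on the strip. Cauchy's estimate then
gives $|f'(is)|\le2\sqrt c$ for real $s$. Now
$f(is)=\ip{Z^{is}uZ^{-is}\eta}{\eta'}$, and the vectors considered are dense in
the unit sphere. Hence
\[
\|Z^{is}uZ^{-is}-Z^{is'}uZ^{-is'}\|\le2\sqrt c\,|s-s'|.\qedhere
\]
\end{proof}

For $j=1,2$ and $i\in\mathbb Z_m$, let $p_{j,i}$ be the indicator function of
the set of $\omega$ that take the value $i$ on the edge $(1,j)$. It is a linear
combination of characters. So for each $j$ the $p_{j,i}$ are orthogonal
projections in the group ring $\mathbb CL$. We put
\[
g_i=p_{1,i}\,s_1+p_{2,i}\,s_2\in\mathbb C\Gamma .
\]

\begin{proposition}\label{path}
Let $\xi\in H_0$ be a unit vector. There are a point-norm continuous path
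$(\alpha_t)_{0\le t\le1}$ of representations of $A$ on
$\ell^2(\Gamma)\otimes H'$ commuting with $\rho(\Gamma)$, and a unit vector
$\zeta$, such that $\alpha_1(A)\subseteq1\otimes\B(H')$ and, for all $a\in A$
and $i\in\mathbb Z_m$,
\[
\ip{\alpha_0(a)\zeta}{\zeta}=\ip{\alpha(a)\xi}{\xi},\qquad
\ip{\alpha_0(a)\rho(g_i)\zeta}{\zeta}=\frac2m\ip{\alpha(a)y_i\xi}{\xi}.
\]
\end{proposition}

\begin{proof}
Put $V_t=UW_{1-t}$ and $\alpha_t(a)=V_t\alpha(a)V_t^*$. By Lemmas \ref{coarse}
and \ref{flow} we have $V_t\sigma_t(g)V_t^*=\rho(g)$, so $\alpha_t(A)$ commutes
with $\rho(\Gamma)$. The same lemmas give the continuity and the statement
about $\alpha_1$. Let $\zeta=V_0\xi$. The first identity is clear. For the
second, note that $\sigma_0(p_{j,i}s_j)\xi=p_{j,i}\,y_i\xi$, and that $p_{j,i}$
has integral $1/m$.
\end{proof}

\section{The Main Theorem}

We first show that non-injectivity supplies unitaries as in section 2, strongly
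correlated with elements of the algebra.

\begin{lemma}\label{data}
Let $C\subseteq A$ be separable $C^*$-algebras, and let $M$ be a non-injective
von Neumann algebra with separable predual. Let $\Psi:A\to M$ be a completely
positive contraction whose restriction to $C$ is a $*$-homomorphism with weakly
dense range. Then for every $\delta>0$ there are a representation $\alpha$ of
$A$ on a separable Hilbert space, a unit vector $\xi$, a finite family
$y=(y_i)$ of unitaries in $\alpha(A)'$, and contractions $c_i\in C$, such that
\begin{equation}\label{corr}
r(y)<1/6,\qquad\re\ip{\alpha(c_i)y_i\xi}{\xi}>1-\delta\quad\text{for all }i.
\end{equation}
\end{lemma}

\begin{proof}
Cutting by a central projection, we may assume that $M$ is finite or properly
infinite. In the first case put $Q=M$. In the second case, Takesaki duality
\cite{Ta} gives $M\cong Q\rtimes_\theta\mathbb R$, where $Q$ is semifinite with
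separable predual. Here $Q$ is not injective, because injectivity passes to
crossed products by $\mathbb R$ (\cite[section 6]{Co}). In both cases let $\Tr$
be a faithful normal semifinite trace on $Q$. Injectivity of the corners
$p_nQp_n$, for projections $p_n$ increasing to $1$, would imply that of $Q$. So
there is a projection $p$ of finite trace such that $pQp$ is not injective.

We use the following result of Haagerup \cite[Lemma 2.2]{Ha85}. A non-injective
finite von Neumann algebra contains a nonzero central projection $z$ and
unitaries $v_1,\dots,v_k$ with $\|\sum_izv_i\otimes\overline{zv_i}\|<k$.
Replace $p$ by $z$, and let $u=(u_i)$ be the family of all products of $l$
factors $zv_i$. Then $r(u)\le r(zv)^l$. So for large $l$ we have unitaries
$u_i$ of $pQp$ with $r(u)<1/6$.

On $L^2(Q)p$ let $y_i^0$ be right multiplication by $u_i^*$, and let
$\xi_0=\Tr(p)^{-1/2}p$. The $y_i^0$ are unitaries commuting with $Q$, and
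\[
r(y^0)<1/6,\qquad u_iy_i^0\xi_0=\xi_0 .
\]
If $M=Q$, put $H_1=L^2(Q)p$ and $\xi_1=\xi_0$. Otherwise let $M$ act on
$H_1=L^2(\mathbb R,L^2(Q)p)$ by the regular representation, in which $x\in Q$
acts at the point $s$ as $\theta_{-s}(x)$. The $y_i^0$, acting pointwise,
commute with $M$. Let $\xi_1=\gamma^{-1/2}1_{[0,\gamma]}\,\xi_0$. Then
\[
\ip{u_iy_i^0\xi_1}{\xi_1}
=\frac1\gamma\int_0^\gamma\ip{\theta_{-s}(u_i)y_i^0\xi_0}{\xi_0}\,ds
\longrightarrow1\qquad(\gamma\to0).
\]
Thus in either case we have a normal representation of $M$ on $H_1$ commuting
with the $y_i^0$, and a unit vector $\xi_1$ with
$\re\ip{u_iy_i^0\xi_1}{\xi_1}>1-\delta$. By Kaplansky's density theorem we may
replace $u_i$ in this inequality by $\Psi(c_i)$, for a contraction $c_i\in C$.

Finally, regard $\Psi$ as a unital completely positive map from the unitization
of $A$ to $\B(H_1)$. Let $\Psi=V^*\alpha(\cdot)V$ be its minimal Stinespring
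dilation. By \cite[Theorem 1.3.1]{Ar} there is a unital $*$-homomorphism
$T\mapsto\tilde T$ from $\Psi(A)'$ to $\alpha(A)'$ with $\tilde TV=VT$. Take
$y_i$ to be the image of $y_i^0$, and $\xi=V\xi_1$.
\end{proof}

Now let $\Gamma$ and $g_i$ be as in section 2, and $\E$ as in \eqref{E}. Ozawa
proved that the wreath product of an amenable group by a free group is bi-exact
(\cite{Oz06}; see also \cite[sections 15.1 and 15.3]{BO}). We need only the
following consequence.

\begin{enumerate}
\item[(AO)] The map $a\otimes b\mapsto ab$ induces a $*$-homomorphism from
$C^*_\lambda(\Gamma)\otimes C^*_\rho(\Gamma)$ to the Calkin algebra of
$\ell^2(\Gamma)$.
\end{enumerate}

\begin{lemma}\label{ess}
Let $(a_i)_{i\in\mathbb Z_m}$ be contractions in $\E$, and let
\[
T=\sum_i\big(a_i\rho(g_i)+a_i^*\rho(g_i)^*\big).
\]
Then $\|T\|\le4$, and the essential norm of $T$ is at most $2\sqrt3$.
\end{lemma}

\begin{proof}
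The $a_i$ commute with the projections $\rho(p_{j,i})$. So
$\sum_ia_i\rho(p_{j,i})$ is a contraction for $j=1,2$, and $\|T\|\le4$.

Next, for contractions $b_i$ on any Hilbert space we have
\begin{equation}\label{kesten}
\Big\|\sum_i\big(b_i\otimes\rho(g_i)+b_i^*\otimes\rho(g_i)^*\big)\Big\|
\le2\sqrt3 .
\end{equation}
To see this, replace $\rho$ by the equivalent representation $\lambda$, and
write $\ell^2(\Gamma)=\bigoplus_{w\in F}\ell^2(Lw)$. The contraction
$\sum_ib_i\otimes\lambda(p_{j,i})$ is diagonal for this decomposition, and
$\lambda(s_j)$ carries $\ell^2(Lw)$ onto $\ell^2(Ls_jw)$. So the operator in
\eqref{kesten} has a matrix over $F$ with contractions in the positions
$(s_j^{\pm1}w,w)$ and zeros elsewhere. Its norm is at most that of the
adjacency operator of the $4$-regular tree, which is $2\sqrt3$ (\cite{Ke}).

Let $\mathcal A$ be the $C^*$-algebra generated by $\E$, $\rho(\Gamma)$ and the
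compact operators on $\ell^2(\Gamma)\otimes H'$. Then
\[
\mathcal J=\mathcal A\cap\big(\B(\ell^2(\Gamma))\otimes\K(H')\big)
\]
is an ideal of $\mathcal A$. It has an approximate unit of projections
$Q_k=1\otimes Q_k'$, with $Q_k'$ of finite rank. Let $\vartheta$ be an
irreducible representation of $\mathcal A$ that vanishes on the compact
operators. We must show that $\|\vartheta(T)\|\le2\sqrt3$.

Suppose first that $\vartheta(\mathcal J)=0$. The algebra $1\otimes\B(H')$ maps
onto the quotient of $\E$ by $C^*_\lambda(\Gamma)\otimes\K(H')$. So there are
contractions $b_i\in\B(H')$ with $a_i-1\otimes b_i\in\mathcal J$, and the
estimate follows from \eqref{kesten}.

Otherwise $\vartheta(Q_k)\to1$ strongly, so
$\|\vartheta(T)\|\le\sup_k\|\vartheta(Q_kTQ_k)\|$. The operator $Q_kTQ_k$ is
obtained from $T$ by replacing $a_i$ with the contraction $Q_ka_iQ_k$, which
lies in a matrix algebra over $C^*_\lambda(\Gamma)$. By (AO) and
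\eqref{kesten}, the essential norm of $Q_kTQ_k$ is at most $2\sqrt3$.
\end{proof}

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and let $A_{\mathcal U}$ be
the norm ultrapower of a separable $C^*$-algebra $A$. For a $C^*$-subalgebra
$C\subseteq A$ we use Kirchberg's relative commutant (\cite{Ki})
\[
\mathcal F(C,A)=(C'\cap A_{\mathcal U})\big/\{x\in A_{\mathcal U}:xC=Cx=0\}.
\]
It has a unit, represented by any sequential approximate unit of $C$. If $A$ is
unital and $C$ contains its unit, then $\mathcal F(C,A)=C'\cap A_{\mathcal U}$.

\begin{proposition}\label{core}
Let $A$ be weakly semiprojective, let $C\subseteq A$ be a $C^*$-subalgebra, and
let $0<\delta<1/8$. Let $\alpha$, $\xi$, $y$ and $c_i\in C$ be as in the
conclusion of Lemma \ref{data}, and let $S\subseteq A$ be finite. Then there
are a representation $\phi$ of $A$, a unit vector $\zeta$, and a nonzero
projection $P$ of finite rank, such that
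\begin{enumerate}
\item[(i)] $|\ip{\phi(a)\zeta}{\zeta}-\ip{\alpha(a)\xi}{\xi}|<\delta$ for
$a\in S$;
\item[(ii)] $\|(1-P)\zeta\|^2<8\delta$;
\item[(iii)] for $(x_n)\in C'\cap A_{\mathcal U}$ the norm limit
$\kappa((x_n))=\lim_{\mathcal U}\phi(x_n)P$ exists, and $\kappa$ defines a
unital representation of $\mathcal F(C,A)$ on the range of $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Index $y$ by $\mathbb Z_m$, and take $(\alpha_t)$ and $\zeta$ from Proposition
\ref{path}. By \eqref{corr},
\[
2\re\sum_i\ip{\alpha_0(c_i)\zeta}{\rho(g_i)^*\zeta}
=\frac4m\sum_i\re\ip{\alpha(c_i)y_i\xi}{\xi}>4-4\delta .
\]
So Proposition \ref{approx} gives a $*$-homomorphism $\phi:A\to\E$ that
satisfies (i), and for which the self-adjoint operator
\[
T=\sum_i\big(\phi(c_i)\rho(g_i)+\phi(c_i^*)\rho(g_i)^*\big)
\]
satisfies $\ip{T\zeta}{\zeta}>4-4\delta$.

Let $P$ be the spectral projection of $T$ for $(7/2,\infty)$. Since
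$2\sqrt3<7/2$, Lemma \ref{ess} shows that $P$ has finite rank, and that the
indicator function of this interval is continuous on the spectrum of $T$. Thus
$P$ is a norm limit of polynomials in $T$ without constant term. Also $T\le4$,
so $1-P\le2(4-T)$. This gives (ii), and in particular $P\ne0$.

Let $(x_n)\in C'\cap A_{\mathcal U}$. All limits below are along $\mathcal U$.
Since $\phi(A)$ commutes with $\rho(\Gamma)$, we have $\|[\phi(x_n),T]\|\to0$,
and hence $\|[\phi(x_n),P]\|\to0$. As $P$ has finite rank, $P\phi(x_n)P$
converges in norm. It follows that $\kappa$ is a well defined $*$-homomorphism
on $C'\cap A_{\mathcal U}$. If $x_nc\to0$ for all $c\in C$, then
$\phi(x_n)T\to0$, and so $\phi(x_n)P\to0$. In the same way, if $x_nc\to c$ for
all $c\in C$, then $\phi(x_n)P\to P$. This proves (iii).
\end{proof}

By a \emph{weak expectation} onto $C\subseteq A$ we mean a completely positive
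contraction $A\to C^{**}$ extending the inclusion of $C$. Conditional
expectations are examples.

\begin{theorem}\label{solid}
Let $A$ be a weakly semiprojective $C^*$-algebra. Let $C\subseteq A$ be a
$C^*$-subalgebra such that $\mathcal F(C,A)$ has no nonzero finite-dimensional
representation.
\begin{enumerate}
\item[(a)] If there is a weak expectation onto $C$, then $C$ is nuclear.
\item[(b)] In the GNS representation of any tracial state of $A$, the weak
closure of $C$ is injective.
\end{enumerate}
In particular, $A$ is nuclear or its central sequence algebra
$\mathcal F(A,A)$ has a nonzero finite-dimensional representation.
\end{theorem}

\begin{proof}
By Lemma \ref{data} and Proposition \ref{core}(iii), there can be no pair
$(M,\Psi)$ as in the hypothesis of Lemma \ref{data}.

(a) If $C$ is not nuclear, then $C^{**}$ is not injective (\cite{CE,Co}). Now
$C^{**}$ is the product of the weak closures of $C$ in a maximal family of
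disjoint cyclic representations. So one of these closures, $M$, is not
injective, and it has separable predual. Composing the weak expectation with
$C^{**}\to M$ gives a map $\Psi$ of the excluded kind.

(b) Let $M$ be the weak closure of $C$. Let $\Psi$ be the GNS representation
followed by the trace preserving conditional expectation onto $M$ (after
compressing by the unit of $M$). If $M$ were not injective, this pair would be
of the excluded kind.
\end{proof}

\begin{theorem}\label{tensor}
Let $A$ and $B$ be separable $C^*$-algebras, with $B$ unital. Suppose that the
completion $A\otimes_\gamma B$ in some $C^*$-norm $\gamma$ is weakly
semiprojective. Then $A$ is nuclear or $B$ is residually finite-dimensional.

In particular, every weakly semiprojective $\Z$-stable $C^*$-algebra is
nuclear.
\end{theorem}

\begin{proof}
Suppose that $A$ is not nuclear, and let $b\in B$ be positive of norm one. We
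will find a finite-dimensional representation of $B$ that does not vanish on
$b$.

Put $\delta=1/20$. As in the previous proof, Lemma \ref{data} applies with
$C=A$, and gives $\alpha$, $\xi$, $y$ and $c_i$. Choose a unital representation
$\beta$ of $B$ on a separable Hilbert space, with a unit vector $\eta$ such
that $\ip{\beta(b)\eta}{\eta}=1$. Fix an index $i$, and let $a=c_ic_i^*$. By
\eqref{corr},
\[
\ip{\alpha(a)\xi}{\xi}=\|\alpha(c_i)^*\xi\|^2>(1-\delta)^2 .
\]
Apply Proposition \ref{core} to $A\otimes1\subseteq A\otimes_\gamma B$, with the
representation $\alpha\otimes\beta$, the vector $\xi\otimes\eta$, the families
$y\otimes1$ and $c\otimes1$, and $S=\{a\otimes b\}$. We obtain $\phi$, $\zeta$,
$P$ and $\kappa$, with
\begin{equation}\label{large}
\ip{\phi(a\otimes b)\zeta}{\zeta}>(1-\delta)^2-\delta>8\delta .
\end{equation}
Let $(e_n)$ be an approximate unit of $A$. Then $x\mapsto(e_n\otimes x)_n$ is a
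unital $*$-homomorphism from $B$ to
$\mathcal F(A\otimes1,A\otimes_\gamma B)$. Composing it with $\kappa$ gives a
finite-dimensional representation of $B$. If this vanished on $b$, we would
have
\[
\phi(a\otimes b)P=\lim_{\mathcal U}\phi(a\otimes1)\,\phi(e_n\otimes b)P=0 .
\]
Since $\phi(a\otimes b)$ is a positive contraction, it would follow that
\[
\ip{\phi(a\otimes b)\zeta}{\zeta}\le\|(1-P)\zeta\|^2<8\delta,
\]
contrary to \eqref{large}.

The last statement is the case $B=\Z$, since $\Z$ is simple and
infinite-dimensional.
\end{proof}

\begin{corollary}\label{simple}
Let $A$ be a separable simple $C^*$-algebra. Suppose that $A$ is $\Z$-stable,
or that $A$ is the tensor product of two unital infinite-dimensional
$C^*$-algebras.
\begin{enumerate}
\item[(a)] If $A$ is weakly semiprojective, then $A$ is nuclear. Moreover $A$
is a Kirchberg algebra, or else $A$ has a nonzero densely defined lower
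semicontinuous trace and is not quasidiagonal.
\item[(b)] Suppose that $A$ satisfies the UCT. Then $A$ is weakly
semiprojective if and only if it is a Kirchberg algebra and $K_*(A)$ is a
direct sum of cyclic groups. It is semiprojective if and only if it is a
Kirchberg algebra and $K_*(A)$ is finitely generated.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) In the tensor product case both factors are simple and
infinite-dimensional, so neither is residually finite-dimensional. Thus in both
cases $A$ is nuclear by Theorem \ref{tensor}.

A simple nuclear $\Z$-stable algebra with no trace as in the statement is
purely infinite (\cite[section 5]{Ro04}). A tensor product of two unital,
simple, infinite-dimensional algebras is purely infinite or stably finite
(\cite[Theorem 4.1.10]{Ro02}), and a unital, nuclear, stably finite algebra has
a tracial state (\cite{Ha14}). Finally, if $A$ were quasidiagonal it would
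embed in some $\prod_kM_{n_k}/\bigoplus_kM_{n_k}$. By the remark after
Definition \ref{wsp} it would have a nonzero finite-dimensional representation,
which is impossible.

(b) Suppose that $A$ is weakly semiprojective and has a trace as in (a). The
trace is bounded and faithful on some nonzero hereditary subalgebra $A_0$. Since
$A_0$ is stably isomorphic to $A$, it is nuclear and satisfies the UCT. A
separable nuclear algebra that satisfies the UCT and has a faithful tracial
state is quasidiagonal (\cite[Corollary B]{TWW}). So $A_0$ is quasidiagonal,
and hence so is $A$, contrary to (a). Therefore $A$ is a Kirchberg algebra.
Both equivalences now follow from the theorems of Spielberg, Lin and Enders
stated in the introduction.
\end{proof}

For $\oh_\infty$-stable algebras there are no traces to exclude, and the UCT is
not needed. By Theorem \ref{tensor}, a simple, weakly semiprojective,
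$\oh_\infty$-stable algebra is a Kirchberg algebra. Enders \cite{En} showed
that a Kirchberg algebra $A$ is semiprojective exactly when $KK(A,\,\cdot\,)$
preserves sequential inductive limits. So this condition, together with
nuclearity, characterizes semiprojectivity among all separable, simple,
$\oh_\infty$-stable $C^*$-algebras.

\begin{remark}
The weak expectation in Theorem \ref{solid}(a) cannot be omitted. By
Kirchberg's embedding theorem, the semiprojective algebra $\oh_2$ contains a
unital copy of $C^*_r(F_2)\otimes\oh_2$.

Also, in Theorem \ref{tensor} one cannot conclude that $B$ is
finite-dimensional. Let $B$ be the algebra of continuous functions on the
Cantor set. The identity map of $C^*(F_2)\otimes B$ is a point-norm limit of
$*$-homomorphisms that factor through finite direct sums of copies of
$C^*(F_2)$. These sums are semiprojective, so $C^*(F_2)\otimes B$ is weakly
semiprojective.
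\end{remark}

\end{document}
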